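\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{hypothesis}{Hypothesis}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\sJ}{\mathsf{J}}

\makeatletter
\@addtoreset{hypothesis}{section}
\makeatother

\begin{document}

\title[Sufficiency of the Plateau angle conditions]{Sufficiency of the Plateau angle conditions for the vector-valued Allen--Cahn equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every nondegenerate minimal partition of a closed manifold with triple and tetrahedral junctions, stable or not, is the limit of solutions of the vector-valued Allen--Cahn equation with the same Morse index. The result holds in every dimension, for all triple-well potentials satisfying the strict triangle inequalities and for all multi-well potentials with equal surface tensions. No symmetry is needed, and nothing is assumed on heteroclinic connections or junction solutions. The proof combines a minimality inequality for partitions with a min-max principle over deformations of the domain.
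\end{abstract}

\maketitle

\section{Introduction}

We ask which configurations of interfaces and junctions arise, as $\eps\to0$, from solutions of the vector-valued Allen--Cahn equation
\begin{equation}\label{ac}
\eps^2\Delta u-\nabla W(u)=0 .
\end{equation}
Here $u:M\to\R^m$, where $(M,g)$ is a closed Riemannian manifold of dimension $n\ge2$, and $W\geq0$ vanishes at $N$ points, the phases. Equation \eqref{ac} is the Euler--Lagrange equation of
\[
J_\eps(u)=\int_M\Big(\frac\eps2|\nabla u|^2+\frac1\eps W(u)\Big).
\]
By a theorem of Baldo \cite{baldo}, $J_\eps$ $\Gamma$-converges to an area functional on partitions, in which the interface between phases $k$ and $l$ is weighted by a surface tension $\sigma_{kl}$.

The classical equilibria of this functional consist of minimal hypersurfaces subject to the \emph{Plateau angle conditions}:
\begin{enumerate}
\item three interfaces meet along a set of codimension two, where their conormals satisfy Young's law $\sigma_{ij}\eta_{ij}+\sigma_{jk}\eta_{jk}+\sigma_{ki}\eta_{ki}=0$;
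\item four such junctions meet along a set of codimension three, in the tetrahedral pattern dictated by the first condition.
\end{enumerate}
For equal tensions and $n=3$, Taylor \cite{taylor} proved that locally area-minimizing films have no other singularities.

Much is known on the \emph{necessity} of these conditions for \eqref{ac}. Bronsard and Reitich \cite{br} obtained Young's law formally. It was proved, under hypotheses on the solution at infinity, by Gui \cite{gui} in the plane and by Alikakos, Antonopoulos, and Damialis \cite{aad} in three dimensions. In the plane, Bethuel \cite{bethuel} showed that all solutions with bounded energy concentrate on stationary networks.

Their \emph{sufficiency} is well understood for two phases, where there are no junctions. Kohn and Sternberg \cite{ks} treated isolated local minimizers. Pacard and Ritor\'e \cite{pr} showed by gluing that every nondegenerate separating minimal hypersurface is a limit of solutions of the scalar equation. De Philippis and Pigati \cite{dpp} gave a variational proof, building on Jerrard and Sternberg \cite{js} and on a minimax property due to White \cite{white}. With junctions, Sternberg and Zeimer \cite{sz} constructed local minimizers near a planar triod, and Flores, Padilla, and Tonegawa \cite{fpt} found solutions of higher energy in special planar domains. Entire junction solutions were constructed under symmetry in \cite{bgs,gs} and, in the plane, as minimizers without symmetry in \cite{ag,ss,afg}. To our knowledge, there has been no counterpart of the Pacard--Ritor\'e theorem with junctions, even for $n=2$.

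The purpose of this paper is to prove one. We make three hypotheses, stated precisely in section \ref{s:setting}.

\begin{hypothesis}
The surface tensions are the edge lengths of a Euclidean simplex.
\end{hypothesis}

\begin{hypothesis}
The interfaces of the given partition are minimal and meet according to the Plateau angle conditions.
\end{hypothesis}

\begin{hypothesis}
The kernel of the second variation comes from isometries of $M$.
\end{hypothesis}

We show that then, \emph{for all small $\eps$, equation \eqref{ac} has a solution which converges to the partition, with convergence of the energy, and whose Morse index equals that of the partition.} For three phases the first hypothesis is just the strict triangle inequality. For any number of phases it holds when the tensions are equal or nearly equal. The third hypothesis can always be achieved by an arbitrarily small change of the metric that does not move the partition. We do not obtain pointwise asymptotics of the solutions.

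Neither scalar proof carries over. Gluing needs nondegenerate connections and junction solutions, which are not available for general $W$. The argument of \cite{dpp} needs a compactness theory for arbitrary critical points, which rests on a monotonicity formula that is lacking for general systems (see the discussion in \cite{lt}). We proceed in two steps. First we show that the partition is a strict local minimizer in $L^1$ under finitely many linear constraints, which extends White's theorem to singular interfaces. For this we use the paired calibrations of Lawlor and Morgan \cite{lm}, in the approximate form introduced by Fischer, Hensel, Laux, and Simon \cite{fhls} and developed for triple lines by Hensel and Laux \cite{hl}; see also \cite{fhls2} for planar networks. The curvature may be unbounded at tetrahedral points, and we control the resulting errors by a Hardy inequality for partitions. Then we minimize, under the same constraints, the maximum of $J_\eps$ over a finite-dimensional family of deformations of $M$. This is a version of the saddle point reduction \cite{amann}. Because the deformations act on the domain, the only information needed about $J_\eps$, besides $\Gamma$-convergence, is the limit of its stress tensor.

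Section \ref{s:setting} contains the hypotheses and three lemmas. In section \ref{s:minimality} we derive the minimality inequality, and in section \ref{s:solutions} we state and prove the theorem.

\section{Setting of the problem and preliminaries}\label{s:setting}

Let $W\in C^2(\R^m)$ be nonnegative, with zeros $a_1,\dots,a_N$, and suppose that $u\cdot\nabla W(u)>0$ for $|u|\ge M_0$. Let $d_W$ be the geodesic distance for the length $\int\sqrt{2W(\gamma)}\,|\dot\gamma|$, and let $\sigma_{kl}=d_W(a_k,a_l)$. We modify $W$ far away so that it is a multiple of $|u|^2$ at infinity, keeping the sign condition. This does not change the $\sigma_{kl}$, since projection onto $\{|u|\le M_0\}$ shortens curves. Nor does it change the solutions, which satisfy $|u|\le M_0$ by the maximum principle.

\begin{hypothesis}[Surface tensions]\label{h1}
There are affinely independent points $p_1=0,p_2,\dots,p_N$ in $V=\R^{N-1}$ with $|p_k-p_l|=\sigma_{kl}$.
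\end{hypothesis}

We put $e_{kl}=(p_k-p_l)/\sigma_{kl}$. For a set $I$ of indices, $V_I$ is the span of the $e_{kl}$ with $k,l\in I$.

For a partition $F=(F_1,\dots,F_N)$ of $M$ into sets of finite perimeter, let $F_{kl}=\partial^*F_k\cap\partial^*F_l$, with unit normal $\nu=\nu_{kl}$ pointing into $F_k$, and let
\[
u_F=\sum_k a_k\one_{F_k},\qquad \mu_F=\sum_{k<l}\sigma_{kl}\,\mathcal H^{n-1}\llcorner F_{kl},\qquad P(F)=\mu_F(M).
\]
We use the following part of Baldo's theorem \cite{baldo}, which is local and so holds on $M$: if $J_\eps(u_\eps)$ is bounded as $\eps\to0$, then a subsequence converges in $L^1$ to some $u_F$, and along it $P(F)\le\liminf J_\eps(u_\eps)$.

We now fix a partition $E$, given by disjoint open sets whose closures cover $M$. Let $I(x)=\{k:x\in\overline{E_k}\}$, and define
\[
\Sigma_{kl}=\{I(x)=\{k,l\}\},\qquad \Gamma=\{|I(x)|=3\},\qquad S=\{|I(x)|=4\}.
\]
Write $\Sigma=\bigcup_k\partial E_k$ and $\mu=\mu_E$. Let $r$, $\rho$, and $D_k$ be the distances to $\Gamma\cup S$, to $S$, and to $E_k$, all truncated at $1$, and put $d_{kl}=D_k+D_l$.

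\begin{hypothesis}[Plateau partition]\label{h2}
The faces $\Sigma_{kl}$ are minimal. At every $x\in M$ the set $I=I(x)$ has at most four elements, and there is a chart $z$ centered at $x$, with values in $V_I\times\R^{n+1-|I|}$ and with $\mathrm{d}z_x$ an isometry, in which
\[
E_k=\{z\cdot e_{kl}>0\text{ for all }l\in I\setminus\{k\}\}\qquad(k\in I).
\]
The chart is smooth if $|I|\le3$. If $|I|=4$, it is $C^{1,\alpha}$ for a fixed $\alpha\in(0,1)$, and smooth off $S$ with $|\nabla^jz|\le C_j\rho^{1+\alpha-j}$ for $j\geq2$.
\end{hypothesis}

The requirement on $\mathrm{d}z_x$ expresses the angle conditions. The regularity assumed is the $C^{1,\alpha}$ regularity of \cite{taylor} together with the scale-invariant form of the smoothness of triple junctions \cite{kns}; compare \cite{mn}.

We write $X\lesssim Y$ if $X\le CY$, with $C$ independent of the competitor $F$. The charts give $\min\{1,\dist(\cdot,\Sigma_{kl})\}\lesssim d_{kl}$. Near a face, $s$ is the signed distance to it, with $\nabla s=\nu$ on the face. We denote by $A$ its second fundamental form and by $\eta$ its inner conormal along $\Gamma$. The mean curvature vector of $\Gamma$ is $H_\Gamma$.

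Let $\bH$ be the space of families $f=(f_{kl})$, with $f_{kl}=-f_{lk}\in H^1(\Sigma_{kl})$, such that
\begin{equation}\label{compat}
\sigma_{ij}f_{ij}+\sigma_{jk}f_{jk}+\sigma_{ki}f_{ki}=0\quad\text{on }\Gamma\cap\{I=\{i,j,k\}\}.
\end{equation}
The second variation is the form
\[
Q(f)=\int\big(|\nabla f|^2-(|A|^2+\Ric(\nu,\nu))f^2\big)\dd\mu+\sum_{k<l}\sigma_{kl}\int_{\Gamma\cap\overline{\Sigma_{kl}}}(H_\Gamma\cdot\eta)f_{kl}^2 ;
\]
see \eqref{second} below. Since $S$ has codimension two in the faces, the Hardy and trace inequalities give
\begin{equation}\label{hardyface}
\int_\Sigma\frac{f^2}{\rho^2\log^2(2/\rho)}+\int_\Gamma\rho^{\beta-1}f^2\le C_\beta\|f\|_{H^1}^2\qquad(\beta>0).
\end{equation}
As $|A|+|H_\Gamma|\lesssim\rho^{\alpha-1}$, the form $Q$ is a compact perturbation of the Dirichlet form and has discrete spectrum in $L^2(\mu)$. The \emph{index} of $E$ is the number of its negative eigenvalues.

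\begin{hypothesis}[Nondegeneracy]\label{h3}
Every element of the kernel of $Q$ is the normal component of a Killing field of $M$.
\end{hypothesis}

The normal components $X\cdot\nu$ of smooth vector fields vanishing near $S$ are dense in $\bH$. Indeed, by \eqref{hardyface} we can cut off near $S$ with translates of a function of $\log\log(2/\rho)$. In a chart at a point of $\Gamma$, the three components of $f$ are functions on a half-space. Subtracting their weighted mean, which has zero trace, leaves a triple satisfying \eqref{compat} everywhere, and we approximate it by smooth triples with the same property. A smooth triple of this kind agrees on $\Gamma$ with some $X\cdot\nu$. Finally, functions with zero trace are limits of smooth functions supported inside the faces, which are clearly of the required form.

The first lemma concerns the stress tensor used in \cite{aad}. Its second part goes back to Luckhaus and Modica \cite{lumo}; see \cite{ls} for systems.

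\begin{lemma}\label{l:stress}
There are maps $w_\eps\to u_E$ in $L^1$ with $J_\eps(w_\eps)\to P(E)$. For any such family,
\begin{equation}\label{stress}
\eps\,\nabla w_\eps\otimes\nabla w_\eps\rightharpoonup(\nu\otimes\nu)\,\mu,\qquad \eps^{-1}W(w_\eps)\rightharpoonup\tfrac12\mu
\end{equation}
as measures, where $(\nabla w\otimes\nabla w)_{ij}=\partial_iw\cdot\partial_jw$.
\end{lemma}

\begin{proof}
Take curves $\gamma_{kl}:\R\to\R^m$, equal to $a_l$ near $-\infty$ and to $a_k$ near $+\infty$, with action close to $\sigma_{kl}$. Use $\gamma_{kl}(s/\eps)$ near $\Sigma_{kl}$ and $a_k$ in the rest of $E_k$. This is well defined for $r\ge C\eps$, and cutting off for $r\le2C\eps$ costs $O(\eps)$. A diagonal argument and the lower bound above give $w_\eps$.

Let $0\le\zeta\le1$ be smooth and supported in disjoint tubes around compact parts of the faces. In the tube of $\Sigma_{kl}$ put $\varphi=\min\{d_W(a_l,\cdot),\sigma_{kl}\}$. Then $|\partial_s\varphi(w_\eps)|\le\sqrt{2W(w_\eps)}\,|\partial_sw_\eps|$, and $\int\zeta\,\partial_s\varphi(w_\eps)\to\int\zeta\dd\mu$ by integration by parts. Hence every limit of the energy densities dominates $\mu$, and so equals $\mu$, because the total masses agree. Subtracting the two integrals, we get
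\[
\int\zeta\Big(\eps|\nabla'w_\eps|^2+\big(\sqrt\eps\,|\partial_sw_\eps|-\sqrt{2W(w_\eps)/\eps}\,\big)^2\Big)\to0,
\]
where $\nabla'$ is the part of the gradient orthogonal to $\nabla s$. Since $\mu(\Gamma\cup S)=0$, \eqref{stress} follows.
\end{proof}

The second lemma provides an approximate calibration.

\begin{lemma}\label{l:cal}
There are continuous vector fields $\xi_1,\dots,\xi_N$, with $|\nabla\xi_k|\lesssim\rho^{\alpha-1}$, such that $\xi_{kl}=(\xi_k-\xi_l)/\sigma_{kl}$ has the following properties.
\begin{enumerate}
\item[(a)] $\xi_{kl}=\nu_{kl}$ on $\Sigma_{kl}$, and $|\xi_{kl}|\le1-c\,d_{kl}^2$ on $M$, for some $c>0$.
\item[(b)] $|\dv\xi_{kl}|\lesssim\rho^{\alpha-2}\min\{d_{kl},\rho\}$.
\item[(c)] Near compact subsets of $\Sigma_{kl}$, the fields $\xi_k,\xi_l$ are $C^1$ and $\xi_{kl}=\nabla s+sY+O(s^2)$. Here $Y$ is tangent to the face, $|Y|+\rho|\nabla Y|\lesssim\rho^{\alpha-1}$, and $Y\cdot\eta=-H_\Gamma\cdot\eta$ on $\Gamma$.
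\end{enumerate}
\end{lemma}

\begin{proof}
We first construct a continuous field of linear maps $R:V\to T_xM$, smooth off $\Gamma\cup S$ and locally $C^{1,1}$ off $S$, such that
\begin{equation}\label{frame}
\|R\|\le1,\qquad Re_{kl}=\nu_{kl}\ \text{on }\Sigma_{kl},\qquad \nabla_\nu(Re_{kl})\cdot\eta=-H_\Gamma\cdot\eta\ \text{on }\Gamma\cap\overline{\Sigma_{kl}},
\end{equation}
and $|\nabla^jR|\lesssim\rho^{\alpha-j}$ for $j=1,2$. Properties \eqref{frame} are preserved by partitions of unity, so we work near a point with index set $I$, and take $R=0$ on $V_I^\perp$. For $|I|=1$ this gives $R=0$. For $|I|=2$ we take $R=\nabla s\otimes e_{kl}$.

Let $|I|=3$. At $y\in\Gamma$, Young's law gives an isometry $R_y$ of $V_I$ onto the normal plane of $\Gamma$ with $R_ye_{kl}=\nu_{kl}$. Orient the three faces cyclically, and let $\sJ$ be the quarter turn of that plane with $\nu=\sJ\eta$ on each of them. Minimality gives
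\[
\nabla_\eta\nu=(H_\Gamma\cdot\nu)\eta+\mathsf b,\qquad \mathsf b\in T_y\Gamma .
\]
For $X\in T_y\Gamma$ we have $\mathsf b\cdot X=\nabla_X\nu\cdot\eta$, by the symmetry of $A$. Since the angles are constant along $\Gamma$, the vector $\mathsf b$ is the same for the three faces. For $v,w$ normal to $\Gamma$ and $X$ tangent to $\Gamma$, define a skew map $\Omega(v)$ by
\[
\Omega(v)w=-(H_\Gamma\cdot\sJ v)\,\sJ w+(\sJ v\cdot w)\,\mathsf b,\qquad \Omega(v)X=-(\mathsf b\cdot X)\,\sJ v .
\]
Then $\Omega(\eta)\nu=\nabla_\eta\nu$ and $\Omega(\nu)\nu\cdot\eta=-H_\Gamma\cdot\eta$ on each face. Let $R^0$ at $\exp_y v$ be the parallel transport of $e^{\Omega(v)}R_y$. It has the first and third properties in \eqref{frame}, and $R^0e_{kl}-\nu_{kl}=O(r^2)$ on $\Sigma_{kl}$. Let $\Omega_{kl}$ generate the shortest rotation taking $R^0e_{kl}$ to $\nu_{kl}$. It is smooth up to $\Gamma$ and vanishes there to second order. Extend it along the normals of the face, and choose angular cutoffs $\chi_{kl}$ with disjoint supports off $\Gamma$, equal to $1$ on $\Sigma_{kl}$, with $|\nabla^j\chi_{kl}|\lesssim r^{-j}$. Then $R=\exp(\sum\chi_{kl}\Omega_{kl})R^0$ is $C^{1,1}$ and satisfies \eqref{frame}.

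Let $|I|=4$. At $x\in S$, the tangent cone determines an isometric embedding $R_x:V_I\to T_xM$ with $R_xe_{kl}=\nu_{kl}$, which is $C^\alpha$ in $x$. Cover the complement of $S$ by Whitney balls, each of which is centered on $\Gamma$, or is centered on a face and misses $\Gamma$, or misses $\Sigma$. Consider such a ball, at distance $\rho$ from $S$, with nearest point $x\in S$. After rescaling by $1/\rho$, the partition in the ball differs from the tangent cone at $x$ by $O(\rho^\alpha)$ in every $C^j$ norm. In a ball missing $\Sigma$, use the parallel transport of $R_x$. In a ball centered on $\Sigma_{kl}$, compose it with the shortest rotation taking $R_xe_{kl}$ to $\nabla s$. In a ball centered on $\Gamma$, use the preceding construction, after extending $R_y$ to the remaining direction of $V_I$ by the normalized projection onto $T_y\Gamma$ of its image under $R_x$. In each case the result is within $O(\rho^\alpha)$ of $R_x$ in the rescaled $C^{1,1}$ norm. Patching the balls therefore gives the required bounds, and $R$ is constructed.

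The length $|Re_{kl}|$ is maximal on $\Sigma_{kl}$, so $Y=\nabla_\nu(Re_{kl})$ is tangent to the face. As the face is minimal, $\dv(Re_{kl})=0$ there. The bounds on $\nabla R$ and $\nabla^2R$ now give (b) for $Re_{kl}$.

By affine independence there are $q_k\in V$ with $q_k\cdot(p_k-p_l)=1$ for all $l\ne k$. Put $\xi_k=R(p_k-\lambda D_k^2q_k)$. Then
\[
|\xi_k-\xi_l|^2\le\sigma_{kl}^2-(2\lambda-C\lambda^2)(D_k^2+D_l^2),
\]
which gives (a) for small $\lambda>0$. The added terms do not affect (b) or (c).
\end{proof}

For any partition $F$ define
\begin{gather*}
\cE(F)=\sum_{k<l}\sigma_{kl}\int_{F_{kl}}(1-\xi_{kl}\cdot\nu),\qquad D_F=\sum_kD_k\one_{F_k},\\
h(F)^2=\int_MD_F,\qquad \omega_\beta=\rho^{\beta-2}\min\{D_F,\rho\}.
\end{gather*}
By (a),
\begin{equation}\label{coercive}
\sum_{k<l}\int_{F_{kl}}\big(|\nu-\xi_{kl}|^2+d_{kl}^2\big)\lesssim\cE(F).
\end{equation}
The divergence theorem gives
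\begin{equation}\label{identity}
P(F)-P(E)=\cE(F)+\int_M\sum_k(\one_{E_k}-\one_{F_k})\dv\xi_k ,
\end{equation}
and by (b) the last integrand is $O(\omega_\alpha)$.

The third lemma is the Hardy inequality that controls this error. Its test fields were suggested by Brakke's calibration of the hypercube cones \cite{brakke}.

\begin{lemma}\label{l:hardy}
Let $0<\beta<1$ and let $K\subset M\setminus S$ be compact. For every partition $F$,
\[
\int_M\omega_\beta+\sum_{k<l}\int_{F_{kl}}\rho^{\beta-2}\min\{d_{kl},\rho\}^2+\int_Kr^{\beta-1}D_F\le C_{\beta,K}\big(\cE(F)+h(F)^2\big).
\]
\end{lemma}

\begin{proof}
Away from $S$ the first two terms are controlled by \eqref{coercive} and the definition of $h$. Away from $\Gamma$ the same holds for the third. So we work in a chart $z=(z',z'')$, $z'\in V_I$, with $c=\dim V_I\in\{2,3\}$, and use its Euclidean structure. Put
\[
\varrho=|z'|,\qquad \gamma=\beta+1-c\in(-2,0),\qquad \ell_k=\max_{l\in I}z\cdot(p_l-p_k).
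\]
For $k\in I$, the function $\ell_k$ is comparable to $D_k$, and $\ell_k\lesssim\varrho$. Let $\zeta$ be a cutoff supported in $\{|z|<\varrho_0\}$. We write $\mathcal R$ for any quantity bounded by $C_\zeta(\cE+h^2)$; the constants $C$ below do not depend on $\zeta$.

If $k\notin I$, then $D_k$ is bounded below in the chart. So the perimeter and the volume of $F_k$ there are at most $\mathcal R$. The divergence theorem for the bounded field $\zeta^2\varrho^{\beta-1}z'$ gives $\int_{F_k}\zeta^2\varrho^{\beta-1}\le\mathcal R$. It remains to show that
\[
\mathcal A=\sum_{k\in I}\int_{F_k}\zeta^2\varrho^\gamma\ell_k
\qquad\text{and}\qquad
\mathcal B=\sum_{k<l\in I}\int_{F_{kl}}\zeta^2\varrho^\gamma(\ell_k^2+\ell_l^2),
\]
which are finite, are at most $\mathcal R$.

Let $\tilde\nu$ be the Euclidean normal of $F_{kl}$. The normalized Riemannian gradient of $z\cdot e_{kl}$ agrees with $\xi_{kl}$ on $\Sigma_{kl}$, and both fields are $C^\alpha$ with derivatives $O(\varrho^{\alpha-1})$. Hence $|\tilde\nu-e_{kl}|\le C(|\nu-\xi_{kl}|+\varrho^{\alpha-1}d_{kl})$, and
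\begin{equation}\label{T}
\mathcal T:=\sum_{k<l\in I}\int_{F_{kl}}\zeta^2\varrho^{\gamma+2}|\tilde\nu-e_{kl}|^2\le\mathcal R+C\varrho_0^{2\alpha}\mathcal B .
\end{equation}
We use twice the identity
\[
\sum_k\int_{F_k}\dv Z_k=-\sum_{k<l}\int_{F_{kl}}(Z_k-Z_l)\cdot\tilde\nu ,
\]
for continuous $W^{1,1}$ fields with $Z_k=0$ when $k\notin I$. Interfaces involving such a $k$ contribute at most $\mathcal R$. From now on, $q_k\in V_I$ is defined by $q_k\cdot(p_k-p_l)=1$ for $l\in I\setminus\{k\}$.

First take $Z_k=\zeta^2\varrho^\gamma\ell_k^2q_k$. Then
\[
(Z_k-Z_l)\cdot(p_k-p_l)=\zeta^2\varrho^\gamma(\ell_k^2+\ell_l^2),\qquad |\dv Z_k|\le C\zeta^2\varrho^\gamma\ell_k+C_\zeta\ell_k .
\]
Replacing $\tilde\nu$ by $e_{kl}$ costs at most $C\sqrt{\mathcal B\mathcal T}$. Therefore
\begin{equation}\label{B}
\mathcal B\le C(\mathcal A+\mathcal T)+\mathcal R .
\end{equation}

Next put $\pi_k=z'+\ell_kq_k$ and $g_k=(|\pi_k|^2+\ell_k^2)^{\gamma/2}$, which is comparable to $\varrho^\gamma$. Take $Z_k=\zeta^2g_k\ell_k\pi_k$. On $E_i$ with $i\ne k$, the map $\pi_k$ is a linear projection of rank $c-1$ onto $\{z'\cdot e_{ik}=0\}$. Thus $\dv\pi_k=c-1$, $\pi_k\cdot\nabla\ell_k=0$, and $\pi_k\cdot\nabla|\pi_k|^2=2|\pi_k|^2$. It follows that
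\[
\dv(g_k\ell_k\pi_k)=g_k\ell_k\Big(c-1+\frac{\gamma|\pi_k|^2}{|\pi_k|^2+\ell_k^2}\Big)\ge\beta g_k\ell_k .
\]
Moreover $\pi_k\cdot(p_k-p_l)=\ell_l$, so that
\[
(Z_k-Z_l)\cdot(p_k-p_l)=\zeta^2(g_k+g_l)\ell_k\ell_l\ge0 .
\]
The term involving $\nabla\zeta$ is at most $C\zeta|\nabla\zeta|\varrho^{\gamma+1}\ell_k$. By Young's inequality its integral is bounded by a small multiple of $\mathcal A$, plus $\mathcal R$. We obtain $\mathcal A\le C\sqrt{\mathcal B\mathcal T}+\mathcal R$. Together with \eqref{B} this gives $\mathcal A+\mathcal B\le C\mathcal T+\mathcal R$. For small $\varrho_0$, \eqref{T} completes the proof.
\end{proof}

\section{Derivation of the minimality inequality}\label{s:minimality}

Given finitely many smooth maps $\psi_i:M\to\R^m$, supported away from $\Gamma\cup S$, define
\[
\Pi u=\Big(\int_M\psi_i\cdot u\Big)_i,\qquad \Pi_0f=\Big(\sum_{k<l}\int_{\Sigma_{kl}}\psi_i\cdot(a_k-a_l)\,f_{kl}\Big)_i .
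\]

\begin{proposition}
Assume Hypotheses \ref{h1} and \ref{h2}, and suppose that $Q(f)>0$ for every nonzero $f\in\bH$ with $\Pi_0f=0$. Then there are $c,\delta_0>0$ such that
\[
P(F)\ge P(E)+c\,\|u_F-u_E\|_{L^1}^2
\]
for every partition $F$ with $\Pi u_F=\Pi u_E$ and $\|u_F-u_E\|_{L^1}\le\delta_0$.
\end{proposition}

\begin{proof}
Where $u_F\ne u_E$ we have $D_F\ge\min\{1,\dist(\cdot,\Sigma)\}$. Hence
\begin{equation}\label{L1}
|\{u_F\ne u_E\}\cap U|\le|\{\dist(\cdot,\Sigma)<\lambda\}\cap U|+h(F)^2/\lambda
\end{equation}
for every open set $U$ and $0<\lambda<1$. In particular $\|u_F-u_E\|_{L^1}\lesssim h(F)$. If the claim fails, there is thus a sequence of partitions $F$ with
\begin{equation}\label{contra}
0<h=h(F)\to0,\qquad \Pi u_F=\Pi u_E,\qquad P(F)-P(E)\le o(h^2).
\end{equation}
We omit the index of the sequence and pass to subsequences freely.

\smallskip
\emph{Step 1: bounds.} We have $\int\omega_\alpha\le\delta^{\alpha/2}\int\omega_{\alpha/2}+C_\delta h^2$ for every $\delta>0$. So \eqref{identity}, \eqref{contra}, and Lemma \ref{l:hardy} give
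\begin{equation}\label{Eh}
\cE(F)\lesssim h^2 .
\end{equation}
Using Lemma \ref{l:hardy} again, first near $S$ and then near the rest of $\Gamma$, we get
\begin{equation}\label{noconc}
\lim_{\delta\to0}\ \limsup\ h^{-2}\int_{\{r<\delta\}}\omega_\alpha=0 .
\end{equation}
Note that $D_F\le\omega_\alpha$.

For fixed $\lambda>0$, the perimeter and the volume of $F_k$ in $\{D_k>\lambda/2\}$ are $O(h^2)$. The Sobolev inequality in $BV$ gives
\begin{equation}\label{far}
|\{D_F>\lambda\}|=O(h^{2n/(n-1)})=o(h^2).
\end{equation}
Also $\mu_F\rightharpoonup\mu$, because $\int\phi\dd\mu_F=-\sum_k\int_{F_k}\dv(\phi\xi_k)+O(\cE(F))$ for smooth $\phi$.

\smallskip
\emph{Step 2: the limiting displacement.} Let $K\subset\Sigma_{kl}$ be a compact smooth domain, and let $U=K\times(-s_0,s_0)$ be a thin tube in Fermi coordinates. Put $G=F_k$ and $b=\one_{E_k}-\one_G$. Phases other than $k$ and $l$ have perimeter $O(h^2)$ and volume $o(h^2)$ in $U$. By \eqref{coercive} and \eqref{Eh},
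\begin{equation}\label{tube}
\int_{U\cap\partial^*G}\big(|\nu-\nabla s|^2+s^2\big)\le C_Kh^2 .
\end{equation}
Define functions on $K$ by
\[
f_h=h^{-1}\int_{-s_0}^{s_0}b\dd s,\qquad m_h=h^{-2}\int_{-s_0}^{s_0}b\,s\dd s .
\]
Since $0\le bs\le D_F$, the functions $m_h$ are bounded in $L^1$, and $f_h^2\lesssim m_h$. Their total variations are bounded by multiples of
\[
h^{-1}\int_{U\cap\partial^*G}|\nu-\nabla s|\qquad\text{and}\qquad h^{-2}\int_{U\cap\partial^*G}|s|\,|\nu-\nabla s| ,
\]
respectively, and these are bounded by \eqref{tube}. So $f_h$ and $m_h$ converge in $L^1(K)$.

The normal segments on which $\one_G$ has a downward jump lie over a set of measure $O(h^2)$, by \eqref{tube}. The same is true of those on which it has no jump, by the bound on $m_h$. On all other segments $G=\{s>hf_h\}$, so that $m_h=f_h^2/2$. Hence $f_h\to f$ and $m_h\to f^2/2$ for some $f=f_{kl}$. By \eqref{far}, the limit does not depend on $s_0$, and
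\begin{equation}\label{limits}
h^{-1}\int_Ub\,\theta\to\int_Kf\theta,\qquad h^{-2}\int_Ub\,s\,\theta\to\frac12\int_Kf^2\theta
\end{equation}
for bounded continuous $\theta$. Exhausting the faces defines $f$ on all of them. From \eqref{noconc}, \eqref{far}, and \eqref{limits} we find
\begin{equation}\label{norm}
\frac12\sum_{k<l}\int_{\Sigma_{kl}}f_{kl}^2=1,\qquad \Pi_0f=0 .
\end{equation}

\smallskip
\emph{Step 3: $f$ belongs to $\bH$.} Let $0\le\chi_0\le1$ be smooth with compact support in the faces. Extend it to the tubes as $\chi=\chi_0\,\theta(s)$, where $0\leq\theta\leq1$ is supported in $(-s_0,s_0)$ and equals $1$ near $0$. Let $Z$ be a tangent field on $\Sigma_{kl}$, extended independently of $s$. Then
\[
\int_{\partial^*G}\chi Z\cdot(\nu-\nabla s)=\int b\dv(\chi Z)=h\int_{\Sigma_{kl}}f\dv_\Sigma(\chi_0Z)+o(h).
\]
Use $|\nu-\nabla s|^2\ge2hZ\cdot(\nu-\nabla s)-h^2|Z|^2$ and $\mu_F\rightharpoonup\mu$, and take the supremum over $Z$. This gives
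\begin{equation}\label{dirichlet}
\int_{\Sigma_{kl}}\chi_0|\nabla f|^2\le\liminf h^{-2}\int_{F_{kl}}\chi\,|\nu-\nabla s|^2 .
\end{equation}
For thin tubes, $|\nu-\nabla s|\le|\nu-\xi_{kl}|+C\rho^{\alpha-1}|s|$ with $C$ independent of $\chi_0$. So by \eqref{coercive}, \eqref{Eh}, and Lemma \ref{l:hardy}, the right side of \eqref{dirichlet} is bounded independently of $\chi_0$. Thus $f_{kl}\in H^1(\Sigma_{kl})$.

To prove \eqref{compat}, extend $\sJ$ to a smooth field of skew maps near a point of $\Gamma$, and let $\phi$ be smooth and supported near that point. The field $\sJ\xi_{kl}$ is orthogonal to $\xi_{kl}$, and in particular to $\nu$ on $\Sigma_{kl}$. Hence
\[
\Big|\sum_k\int(\one_{E_k}-\one_{F_k})\dv(\phi\,\sJ\xi_k)\Big|
=\Big|\sum_{k<l}\sigma_{kl}\int_{F_{kl}}\phi\,\sJ\xi_{kl}\cdot(\nu-\xi_{kl})\Big|\lesssim h\,\|\phi\|_{L^2(\mu_F)} .
\]
By \eqref{L1} with $\lambda=h/\sqrt\delta$, the region $\{r<\delta\}$ contributes at most $C_\phi\sqrt\delta\,h$ to the left side. So we may divide by $h$ and pass to the limit by \eqref{limits}, obtaining
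\[
\Big|\sum_{k<l}\sigma_{kl}\int_{\Sigma_{kl}}f_{kl}\,\nabla\phi\cdot\sJ\nu_{kl}\Big|\lesssim\|\phi\|_{L^2(\mu)} .
\]
Here we absorbed the term without derivatives of $\phi$, using $f\in L^2$. Now take $\phi=\phi_0\,\theta(r/\delta)$ and let $\delta\to0$. The right side tends to zero. Since $\sJ\nu=-\eta$ on $\Gamma$ for the cyclic orientation, the sum on the left tends to $\int_\Gamma\phi_0(\sigma_{ij}f_{ij}+\sigma_{jk}f_{jk}+\sigma_{ki}f_{ki})$. As $\phi_0$ is arbitrary, \eqref{compat} holds.

\smallskip
\emph{Step 4: the lower bound.} Choose $\chi_0=1$ on the part of the faces where $r\ge\delta$, and take $s_0<\delta$. The integrand of $\cE(F)$ is nonnegative. So \eqref{identity} and \eqref{far} give
\begin{equation}\label{split}
P(F)-P(E)\ge\sum_{k<l}\sigma_{kl}L_{kl}-C\int_{\{r<2\delta\}}\omega_\alpha-o(h^2),
\end{equation}
where, with integrals over the tube of $\Sigma_{kl}$,
\[
L_{kl}=\int_{F_{kl}}\chi\,(1-\xi_{kl}\cdot\nu)+\int\chi\,b\dv\xi_{kl} .
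\]
Write
\[
1-\xi_{kl}\cdot\nu=\tfrac12|\nu-\nabla s|^2+(\nabla s-\xi_{kl})\cdot\nu .
\]
In the integral of the last term we may replace $F_{kl}$ by $\partial^*G$, with an error at most $C_{\chi_0}s_0h^2$. The field $\nabla s-\xi_{kl}$ vanishes on $\Sigma_{kl}$, so the divergence theorem yields
\[
L_{kl}=\frac12\int_{F_{kl}}\chi|\nu-\nabla s|^2+\int b\,\big(\chi\Delta s+\nabla\chi\cdot(\nabla s-\xi_{kl})\big)+O(s_0h^2).
\]
Near the face we have
\[
\Delta s=-s\,(|A|^2+\Ric(\nu,\nu))+O(s^2),\qquad \nabla\chi\cdot(\nabla s-\xi_{kl})=-s\,Y\cdot\nabla\chi_0+O(s^2).
\]
We apply \eqref{limits} and \eqref{dirichlet}, and then let $s_0\to0$. The resulting lower bound for $h^{-2}L_{kl}$ is
\begin{equation}\label{local}
\frac12\int_{\Sigma_{kl}}\Big(\chi_0|\nabla f|^2-\chi_0(|A|^2+\Ric(\nu,\nu))f^2+\chi_0\dv_\Sigma(f^2Y)\Big),
\end{equation}
where we integrated the last term by parts.

By Lemma \ref{l:cal}(c) and \eqref{hardyface}, $\dv_\Sigma(f^2Y)$ and $f^2|Y|/\rho$ are integrable. Thus there is no flux through $S$, and
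\[
\int_{\Sigma_{kl}}\dv_\Sigma(f^2Y)=-\int_{\Gamma\cap\overline{\Sigma_{kl}}}f^2\,Y\cdot\eta=\int_{\Gamma\cap\overline{\Sigma_{kl}}}(H_\Gamma\cdot\eta)f^2 .
\]
Letting $\delta\to0$ in \eqref{split} and using \eqref{noconc}, we conclude that
\[
\liminf h^{-2}\big(P(F)-P(E)\big)\ge\tfrac12Q(f).
\]
By \eqref{norm}, $Q(f)>0$. This contradicts \eqref{contra}.
\end{proof}

The same computation identifies $Q$ as the second variation. Let $X$ be a smooth field vanishing near $S$, with flow $\Phi_\tau$, and apply \eqref{identity} to $F=\Phi_\tau(E)$. The integrand of $\cE(F)$ is $O(\tau^2)$, and the volume integrand is $O(\tau)$ on a layer of thickness $O(\tau)$. So $\{r<2\delta\}$ contributes $O(\delta\tau^2)$. In the tubes the interfaces are smooth graphs, and $\tau^{-2}L_{kl}$ converges to \eqref{local} with $f=X\cdot\nu$. Hence
\begin{equation}\label{second}
P(\Phi_\tau(E))=P(E)+\tfrac12\tau^2Q(X\cdot\nu)+o(\tau^2).
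\end{equation}

\section{Construction of the solutions}\label{s:solutions}

We can now prove the main result.

\begin{theorem}
Assume Hypotheses \ref{h1}, \ref{h2}, and \ref{h3}, and let $\kappa$ be the index of $E$. For every sufficiently small $\eps>0$ there is a classical solution $v_\eps$ of \eqref{ac} with Morse index $\kappa$, such that
\[
v_\eps\to u_E\ \text{ in }L^1(M),\qquad J_\eps(v_\eps)\to P(E)\qquad\text{as }\eps\to0 .
\]
In particular, $v_\eps$ satisfies \eqref{stress}.
\end{theorem}

\begin{proof}
\emph{Step 1: deformations and constraints.} Let $f_1,\dots,f_{\kappa'}$ be an orthonormal basis of the eigenfunctions of $Q$ with nonpositive eigenvalue, the first $\kappa$ eigenvalues being negative. For $i>\kappa$, choose a Killing field $X_i$ with $X_i\cdot\nu=f_i$. For $i\le\kappa$, choose a smooth field $X_i$, vanishing near $S$, with $X_i\cdot\nu$ close to $f_i$ in $\bH$.

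For $i\leq\kappa$ we then subtract from $X_i$ the field $\chi\,s\,(\nu\cdot\nabla_\nu X_i)\nabla s$, with $\chi$ as in section \ref{s:minimality} and $\nu\cdot\nabla_\nu X_i$ evaluated on the face. This does not change $X_i\cdot\nu$, and it makes $\nu\cdot\nabla_\nu X_i$ as small as we wish in $L^2(\mu)$. We can thus arrange that
\begin{equation}\label{negative}
Q(X\cdot\nu)+\int(\nu\cdot\nabla_\nu X)^2\dd\mu<0\qquad\text{for }X=\sum_{i\le\kappa}t_iX_i,\quad t\neq0 .
\end{equation}

Choose $\psi_1,\dots,\psi_{\kappa'}$ such that, on each face, $\psi_i\cdot(a_k-a_l)/\sigma_{kl}$ is close to $f_i$ in $L^2$. Then $\Pi_0$ is close to the map giving the coefficients in the basis $f_i$. Since the remaining spectrum of $Q$ is bounded away from zero, $Q$ is positive definite on $\ker\Pi_0$, so the Proposition applies. Moreover, the matrix
\begin{equation}\label{matrix}
\big(\Pi_0(X_i\cdot\nu)\big)_{i\le\kappa'}
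\end{equation}
is close to the identity, hence invertible.

For $t\in\R^{\kappa'}$ let $\Phi_t$ be the time-one flow of $\sum t_iX_i$. We regard $\R^\kappa$ as a subspace of $\R^{\kappa'}$. For $t\in\R^\kappa$ put
\[
\mathcal J_\eps(u,t)=J_\eps(u\circ\Phi_t^{-1})=\int_M\Big(\frac\eps2|\mathrm du|_t^2+\frac1\eps W(u)\Big)j_t ,
\]
where $|\cdot|_t$ is the norm of covectors in the metric $\Phi_t^*g$ and $j_t$ is the Jacobian of $\Phi_t$. This functional is $C^2$ on $H^1(M;\R^m)\times\R^\kappa$.

Suppose that $u_\eps\to u_E$ in $L^1$ and $J_\eps(u_\eps)\to P(E)$. By \eqref{stress}, $\mathcal J_\eps(u_\eps,\cdot)$ converges in $C^2_{\mathrm{loc}}$ to
\[
\widetilde P(t)=\frac12\int(|\nu|_t^2+1)\,j_t\dd\mu=P(\Phi_t(E))+\frac12\int(|\nu|_t-1)^2j_t\dd\mu .
\]
By \eqref{second}, $\nabla\widetilde P(0)=0$, and the Hessian of $\widetilde P$ at $0$ is the form in \eqref{negative}. (Its second term was found by Le \cite{le} for the scalar equation.) Fix a closed ball $B\subset\R^\kappa$ centered at $0$ on which the Hessian of $\widetilde P$ is negative definite. Then $\max_B\widetilde P=\widetilde P(0)=P(E)$.

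\smallskip
\emph{Step 2: the min-max problem.} We minimize
\[
G_\eps(u)=\max_{t\in B}\mathcal J_\eps(u,t)
\]
over the maps $u\in H^1$ with $\Pi u=\Pi u_E$ and $\|u-u_E\|_{L^1}\le\delta_0$.

Let $w_\eps$ be as in Lemma \ref{l:stress}. By a change of variables, the maps $t\mapsto\Pi(w_\eps\circ\Phi_t^{-1})$ on $\R^{\kappa'}$ converge in $C^1_{\mathrm{loc}}$ to the corresponding map for $u_E$. The differential of the latter at $0$ is minus the matrix \eqref{matrix}. So after composing $w_\eps$ with diffeomorphisms tending to the identity, we may assume that $\Pi w_\eps=\Pi u_E$. Thus $w_\eps$ is admissible for small $\eps$, and $G_\eps(w_\eps)\to P(E)$ by Step 1.

The functional $G_\eps$ is weakly lower semicontinuous and dominates $J_\eps$. Hence it has an admissible minimizer $u_\eps$, and
\[
\limsup J_\eps(u_\eps)\le\limsup G_\eps(u_\eps)\le P(E).
\]
By Baldo's theorem, every subsequence has a further subsequence converging to some $u_F$ with $P(F)\le P(E)$. The constraints pass to the limit, so the Proposition gives $F=E$. Therefore $u_\eps\to u_E$ and $J_\eps(u_\eps)\to P(E)$. In particular, the $L^1$ constraint is inactive for small $\eps$.

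Step 1 now applies to $u_\eps$. For small $\eps$, the function $\mathcal J_\eps(u_\eps,\cdot)$ has negative definite Hessian on $B$ and a unique maximum point $t_\eps$, and $t_\eps\to0$. By the implicit function theorem, $G_\eps$ is $C^2$ near $u_\eps$ and $G_\eps'(u_\eps)=\partial_u\mathcal J_\eps(u_\eps,t_\eps)$. Set
\[
v_\eps=u_\eps\circ\Phi_{t_\eps}^{-1}.
\]
Then $v_\eps\to u_E$ and $J_\eps(v_\eps)\to P(E)$.

\smallskip
\emph{Step 3: the equation.} There are Lagrange multipliers $\lambda_i$ such that
\begin{equation}\label{lagrange}
-\eps\Delta v_\eps+\eps^{-1}\nabla W(v_\eps)=\sum_{i\le\kappa'}\lambda_i\psi_i^\eps,\qquad \psi^\eps_i=(\psi_i/j_{t_\eps})\circ\Phi_{t_\eps}^{-1}.
\end{equation}
By elliptic regularity, $v_\eps$ is $C^2$. For $i\le\kappa$, let $X_i^\eps=(\partial_{t_i}\Phi_t)\circ\Phi_t^{-1}$ at $t=t_\eps$. For $i>\kappa$, let $X_i^\eps=X_i$. Put $y_i=\mathrm dv_\eps(X_i^\eps)$.

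We claim that $J_\eps'(v_\eps)y_i=0$ for every $i$. For $i\le\kappa$ this holds because $t_\eps$ is an interior maximum point. For $i>\kappa$ it holds because $J_\eps$ is invariant under isometries. Testing \eqref{lagrange} with $y_i$ therefore gives
\[
\sum_j\lambda_j\int_M\psi_j^\eps\cdot y_i=0\qquad\text{for all }i\le\kappa' .
\]
Integrate by parts and use $v_\eps\to u_E$ in $L^1$, together with the smooth convergences $\psi_j^\eps\to\psi_j$ and $X_i^\eps\to X_i$. We see that the matrix $(\int\psi_j^\eps\cdot y_i)$ converges to \eqref{matrix}. It is thus invertible for small $\eps$, and all the $\lambda_j$ vanish. Hence $v_\eps$ solves \eqref{ac}.

\smallskip
\emph{Step 4: the index.} Let $\mathcal Q=J_\eps''(v_\eps)$. Let $\mathcal N$ and $\mathcal K$ be the spans of the $y_i$ with $i\le\kappa$ and $i>\kappa$, respectively, and let
\[
\mathcal Z=\{w\circ\Phi_{t_\eps}^{-1}:\Pi w=0\}=\Big\{y:\int\psi_j^\eps\cdot y=0\text{ for all }j\Big\}.
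\]
By the invertibility just proved, $\dim\mathcal N=\kappa$ and $H^1=\mathcal Z\oplus\mathcal N\oplus\mathcal K$. By invariance, $\mathcal K$ lies in the kernel of $\mathcal Q$.

Since $v_\eps$ is a critical point, the Hessian of $\mathcal J_\eps$ at $(u_\eps,t_\eps)$ in the direction $(w,t)$ equals
\[
\mathcal Q\Big(w\circ\Phi_{t_\eps}^{-1}-\sum_{i\le\kappa}t_iy_i\Big).
\]
This is clear for smooth $w$ and follows in general by density. Taking $w=0$ shows that $\mathcal Q$ is negative definite on $\mathcal N$. The Hessian of $G_\eps$ in the direction $w$ is the maximum of this expression over $t$, and it is nonnegative when $\Pi w=0$. That is,
\[
\max_{y'\in\mathcal N}\mathcal Q(y+y')\ge0\qquad\text{for all }y\in\mathcal Z .
\]
The maximum is attained when $y+y'$ is $\mathcal Q$-orthogonal to $\mathcal N$. So $\mathcal Q$ is nonnegative on the $\mathcal Q$-orthogonal complement of $\mathcal N$, and its index is $\kappa$.
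\end{proof}

Hypothesis \ref{h3} can be removed at the cost of perturbing the metric.

\begin{corollary}
Assume only Hypotheses \ref{h1} and \ref{h2}. There are metrics arbitrarily close to $g$ in $C^\infty$, and equal to $g$ to first order along $\Sigma$, for which the conclusion of the Theorem holds.
\end{corollary}

\begin{proof}
Take $\chi$ as in section \ref{s:minimality}, with $\chi_0$ positive somewhere on each component of each face. For the metric $e^{2\lambda\chi s^2}g$, the partition still satisfies Hypothesis \ref{h2}, and its second variation is $Q(f)+2(n-1)\lambda\int\chi_0f^2\dd\mu$. For small $\lambda>0$, this form is negative definite on the negative eigenspaces of $Q$. It is positive definite on their complement, since by unique continuation no nonzero element of $\ker Q$ vanishes on $\{\chi_0>0\}$. Thus it is nondegenerate and has index $\kappa$.
\end{proof}

We close with an example. Let $W$ be any triple-well potential as in section \ref{s:setting} whose tensions satisfy the strict triangle inequalities. Divide the round sphere $\mathbb S^n$ into three lunes meeting at the angles given by Young's law. The faces are hemispheres, and $Q(f)=\int(|\nabla f|^2-(n-1)f^2)\dd\mu$. By \eqref{compat}, this form splits into two Neumann problems and one Dirichlet problem on a hemisphere. Hence the index is two, and the kernel has dimension $2n-1$ and is generated by rotations. So \eqref{ac} has, for all small $\eps$, a solution of Morse index two converging to this partition, with no symmetry assumption on $W$.

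\end{document}
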